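\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\def\GG{\mathbb{G}}
\def\SS{\mathbb{S}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\mm{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\sv{\mathsf{v}}
\def\one{\mathbf{1}}
\def\Sp{\mathrm{Sp}}
\def\map{\mathrm{map}}
\def\Prim{\mathrm{Prim}}
\def\Hom{\mathrm{Hom}}

\begin{document}
\title{Rigidity in $K(n)$-local homotopy theory at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that at the prime $2$ the categories of $K(n)$-local and of $E(n)$-local spectra are rigid for every $n$: each is determined by its triangulated homotopy category. This was known for $n=1$ by work of Roitzheim and Ishak. The main difficulty is to identify a spectrum of which we know only the homotopy groups, as a module over the operations in Morava $E$-theory. As in the work of Bobkova and Goerss on the top fiber of the duality resolution, a multiplicative relation determines a few classes to first order, and Nakayama's Lemma supplies the equivalence.
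\end{abstract}
\maketitle

Chromatic homotopy theory studies $p$-local spectra through their localizations. For each $n\geq 1$ there is the category $\Sp_n$ of $E(n)$-local spectra and, inside it, the layer $\Sp_{K(n)}$ of $K(n)$-local spectra. Both are stable $\infty$-categories, but most calculations take place in their homotopy categories, where only the triangulated structure is left. One can ask how much has been forgotten. A stable $\infty$-category $\cL$ is \emph{rigid} if every stable $\infty$-category whose homotopy category is equivalent to $h\cL$, as a triangulated category, is itself equivalent to $\cL$. Schwede proved that the category of all spectra is rigid, first at the prime $2$ \cite{Sch01} and then in general \cite{Sch07}.

After localization the answer depends on the prime. If $p$ is large compared with $n$, then $h\Sp_n$ is also the homotopy category of a purely algebraic category, and $\Sp_n$ is not rigid. This was proposed by Franke \cite{Fr}; see \cite{Ps} and \cite{PP} for proofs. The remaining question concerns small primes.

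The model case is $n=1$ and $p=2$. Here Roitzheim \cite{Ro} proved that $\Sp_1$ is rigid, and Ishak \cite{Is} did the same for $\Sp_{K(1)}$; there is an equivariant extension in \cite{PR}. These proofs follow explicit homotopy classes and $v_1$-self maps through a comparison functor, using Toda brackets, and they rest on complete knowledge of the homotopy groups at height one. At $n=p=2$ even the Adams--Novikov $E_2$-term is formidable \cite{SW}, and at greater heights it is unknown. To our knowledge, rigidity has not been established for any $n\geq 2$ at any prime.

We settle the question at the prime $2$ for all heights. Write $\map(-,-)$ for mapping spectra in a stable $\infty$-category.

\begin{thm}\label{main}
Let $p=2$ and $n\geq 1$. Let $\cL$ be either $\Sp_{K(n)}$ or $\Sp_n$, and let $\one$ be the sphere in $\cL$. Suppose $\cC$ is a stable $\infty$-category and $\Phi:h\cL\to h\cC$ is an exact equivalence. Then the functor $\map(\Phi\one,-)$ takes values in $\cL$ and is an equivalence
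$$
\cC\xrightarrow{\ \simeq\ }\cL
$$
which carries $\Phi\one$ to $\one$. In particular, $\Sp_{K(n)}$ and $\Sp_n$ are rigid.
\end{thm}

The proof requires no calculation of the homotopy groups of a local sphere. It has a parallel in a different problem. In building the duality resolution at $n=p=2$, Bobkova and Goerss \cite{BG} meet a spectrum of which they know only the Morava module. They find a homotopy class whose product with $\overline{\kappa}\eta$ cannot vanish, deduce that it is a unit modulo the maximal ideal, and then construct a map which is an equivalence by Nakayama's Lemma.

Our unknown spectrum is
$$
Y=\map(\Phi\one,\Phi E),
$$
where $E$ is Morava $E$-theory. Its homotopy groups are $E_*$, with the usual action of the ring of operations $\Lambda=E_*[[\GG]]$. This does not determine $Y$: in an algebraic model it would be an Eilenberg--Mac\,Lane spectrum. What we must find out is how the classes $v_j\in BP_*$ act on $BP_*Y$. The $K(n)$-local case of the proof has three steps.

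First, in Section \ref{sec:compare}, we use the relation between $\eta$ and twice the identity of the Moore spectrum to show that $v_1$ acts as it does for $E$.

Second, in Section \ref{sec:classes}, we show that this forces $v_2,\dots,v_n$ to act correctly to first order. The formula for the right unit expresses the commutator of an operation with a lift of $v_{j+1}$ in terms of the $2^j$th iterate of one derivation of $\Lambda$, and that derivation is controlled by $v_1$. This is the main point of the paper; see Theorem \ref{classes}.

Third, in Section \ref{sec:mapping}, we produce an equivalence $Y\simeq E$ and show by counting that it identifies the two rings of operations. Theorem \ref{main} follows for $\Sp_{K(n)}$, and we then assemble the layers to obtain $\Sp_n$.

Section \ref{sec:recall} contains background. Section \ref{sec:center} contains the algebra of $\Lambda$ needed in the second step.

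\subsection*{Attributions}
The comparison functor is due to Schwede and Shipley \cite{SS}. The use of the Moore spectrum to recover $\eta$ is Schwede's \cite{Sch01}, and is also the starting point of \cite{Ro} and \cite{Is}. As in \cite{BG}, we identify an unknown spectrum by checking a map modulo the maximal ideal. The idea of looking for classes with durable multiplicative properties is credited there to Mahowald, and the use of Nakayama's Lemma goes back to \cite{GHMR}. Proposition \ref{YisE} is a recognition result of Milnor--Moore type; compare \cite{LS}.

\tableofcontents

\section{Recollections on Morava $E$-theory}\label{sec:recall}

From now on $p=2$ and $n\geq 1$ is fixed. Smash products are not localized unless we say so. Everything in this section is standard.

\subsection{The stabilizer group}
Let $v_j\in BP_*$ be the Hazewinkel generators, with $v_0=2$, and let $I_j=(v_0,\dots,v_{j-1})$. By \cite[\S4.3]{Rav} we have $\eta_R(v_1)=v_1+2t_1$ and, for $j\geq 1$,
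\begin{equation}\label{etaR}
\eta_R(v_{j+1})\equiv v_{j+1}+v_jt_1^{2^j}+v_j^2t_1 \pmod{I_j}.
\end{equation}
Let $k=\FF_{2^n}$ and let $E$ be the Morava $E$-theory of the Honda formal group over $k$, so that
$$
E_*=W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}],\qquad |u|=-2.
$$
The standard orientation sends $v_j$ to $\sv_j$, where $\sv_0=2$, $\sv_j=u_ju^{1-2^j}$ for $0<j<n$, and $\sv_n=u^{1-2^n}$. We use two fonts because $v_j$ and $\sv_j$ will act on the same groups in ways that are not known to be related. Write $\mm=I_nE_*$ and $K_*=E_*/\mm$.

The stabilizer group $\GG=\SS\rtimes\mathrm{Gal}(k/\FF_2)$ acts on $E$, and $\SS$ acts $W(k)$-linearly on $E_*$. We need two subgroups of $\SS$.
\begin{itemize}
\item The group $Z=\ZZ_2^\times$ is central in $\GG$, and $z\in Z$ acts on $E_{2m}$ as multiplication by $z^{-m}$.
\item An element $\zeta$ of $k^\times\subseteq\SS$ fixes each $\sv_j$ and multiplies $u$ by the Teichm\"uller lift of $\zeta$.
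\end{itemize}

Write $E_*E=\pi_*(E\wedge E)$. For $b\in E_*E$ and $g\in\GG$, let $b(g)\in E_*$ be the image of $b$ under $1\wedge g$ followed by multiplication. Then $\eta_L(e)(g)=e$ and $\eta_R(e)(g)=g(e)$. In particular, $t_1$ defines a continuous function $\GG\to E_2$ with
\begin{equation}\label{action}
\begin{split}
g(\sv_1)&=\sv_1+2t_1(g),\\
g(\sv_{j+1})&\equiv\sv_{j+1}+\sv_jt_1(g)^{2^j}+\sv_j^2t_1(g)\pmod{I_jE_*},\qquad 1\leq j<n.
\end{split}
\end{equation}
There is an element $g\in\SS$ with $t_1(g)\notin\mm$, namely the formal sum of $x$ and $x^2$.

\subsection{The $K(n)$-local category}
We use the following facts from \cite{HS}.

\begin{prop}\label{HSfacts}
Let $X$ be a $K(n)$-local spectrum and $V$ a finite complex of type $n$.
\begin{enumerate}
\item If $E^*X=0$, then $X=0$.
\item $L_{K(n)}V$ is a compact generator of $\Sp_{K(n)}$, and $\Sp_{K(n)}$ has no localizing subcategories other than $0$ and itself.
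\item $X$ is compact if and only if $E^*X$ is finite in each degree. In that case $X$ is $K(m)$-acyclic for all $m\neq n$.
\end{enumerate}
\end{prop}

Part (1) holds because $K(n)$ is in the thick subcategory generated by $E$. For the rest see Theorems 7.3, 7.5 and 8.5 of \cite{HS}.

\begin{rem}\label{lift}
Let $X$ be any spectrum such that $\sv_0,\dots,\sv_{n-1}$ is a regular sequence on $\pi_*(E\wedge X)$. Lifting a basis of $\pi_*(E\wedge X)/\mm$ gives a $K(n)$-equivalence from a free $E$-module to $E\wedge X$. Hence every $K_*$-linear map $\pi_*(E\wedge X)/\mm\to K_*$ is induced by a map of $E$-modules $E\wedge X\to E$, and so by a map $X\to E$.
\end{rem}

\subsection{Operations}
Let $\Lambda=[E,E]_*$ be the graded ring of operations. There are isomorphisms
\begin{equation}\label{Lambda}
\Lambda\cong E_*[[\GG]]\cong\Hom_{E_*}(E_*E,E_*),
\end{equation}
and evaluation maps $E_0E$ onto the ring of continuous functions $\GG\to k$. See \cite{Hov} and \cite[\S1.4]{BG}.

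We regard $E_*[[\GG]]$ as the $E_*$-valued measures on $\GG$. It is concentrated in even degrees, torsion-free, and compact in each degree. The finite sums $\sum e_ig_i$ are dense in it, and $ge=g(e)g$. The second isomorphism in \eqref{Lambda} is integration of the functions $b(g)$. For $a\in\Lambda$ and $x\in E_*$ we write $a(x)$ for the action on homotopy; thus $a(1)$ is the total mass of $a$.

\begin{lem}\label{faithful}
The action of $\Lambda$ on $E_*$ is faithful.
\end{lem}

\begin{proof}
If $a$ acts as zero, the corresponding functional on $E_*E$ vanishes on $\eta_R(E_*)$. These elements generate $E_*E$ rationally as a left module, and $E_*$ is torsion-free. Hence the functional is zero.
\end{proof}

\subsection{Comodules}
By a comodule we mean a graded $BP_*BP$-comodule $M$, with coaction $\psi$. Put $d(x)=1\otimes x-\psi(x)$ and let $\Prim\,M$ be the kernel of $d$. Call $M$ \emph{acyclic} if $\mathrm{Ext}^s_{BP_*BP}(BP_*,M)=0$ for $s>0$.

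Every comodule is a filtered colimit of finitely presented ones \cite{MR}. So a nonzero comodule has a nonzero primitive, and
\begin{equation}\label{socle}
\text{a map of comodules which is injective on primitives is injective.}
\end{equation}
The functor $E_*\otimes_{BP_*}(-)$ is exact on comodules, and $\Prim(v_n^{-1}BP_*/I_n)=\FF_2[v_n^{\pm1}]$. See \cite{Lan} and \cite[Theorem 4.3.2]{Rav}.

\begin{lem}\label{acyclic}
Let $A$ be a $2$-local ring spectrum with homotopy in even degrees, and let $M$ be an $A$-module. Then $BP_*M$ is acyclic, and the Hurewicz map is an isomorphism $\pi_*M\cong\Prim\,BP_*M$.
\end{lem}

\begin{proof}
The unit of $A$ extends over $BP$, which has only even cells. Thus $M$ is a retract of $BP\wedge M$. Both statements hold for $BP\wedge M$, whose homology is an extended comodule, and both pass to retracts.
\end{proof}

\section{The center of $\Lambda/2$}\label{sec:center}

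In this section $n\geq 2$. If $w\in\Lambda_2$ is central modulo $2$, we obtain a continuous derivation of $\Lambda$ by setting
$$
D_w(a)=\tfrac12(aw-wa).
$$
The basic example is $w=\sv_1$. By \eqref{action}, $D_{\sv_1}$ is $E_*$-linear and $D_{\sv_1}(g)=t_1(g)g$; that is, it multiplies a measure by the function $t_1$. We will show that the iterates of $D_w$ are governed by the single element $w(1)$.

\begin{prop}\label{centralizer}
If $q\in\Lambda$ commutes with $E_0$ modulo $2$, then $q\in E_*[[Z]]+2\Lambda$.
\end{prop}

\begin{proof}
After multiplying by a power of $u$ we may assume $q$ has degree zero. Let $R=E_0/2$, a complete local domain, and let $L$ be its field of fractions.

Let $\ell:E_0E\to E_0$ be the functional of $q$. For $e\in E_0$, the functionals of $qe$ and $eq$ are $b\mapsto\ell(\eta_R(e)b)$ and $b\mapsto\ell(\eta_L(e)b)$. So $\ell$ induces an $R$-linear map $\bar\ell:\cO\to R$, where
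$$
\cO=E_0E/(2,\ \eta_R(e)-\eta_L(e)\ :\ e\in E_0).
$$
The ring $E_0E$ classifies isomorphisms between two pullbacks of the formal group of $E$. Hence $\cO$ is the ring of functions on the automorphism scheme of that formal group over $R$.

Evaluation on $Z$ defines a map
$$
\rho:\cO\longrightarrow C(Z,R)
$$
to the ring of locally constant functions. The functions are locally constant because, in characteristic $2$, the $z$-series modulo $x^{2^r}$ depends only on $z$ modulo $2^r$.

Over $L$ the formal group has height one, since $u_1\neq 0$. By Lazard's theorem its automorphism scheme is then pro-\'etale, and its geometric points are exactly the elements of $Z$; see \cite[Lecture 14]{Lu10} and \cite[Appendix A2]{Rav}. Thus $\rho\otimes L$ is an isomorphism. It follows that the kernel of $\rho$ is $R$-torsion, and so $\bar\ell$ vanishes on it.

Next we check that $\rho$ is onto. Let $U\subseteq Z$ be open and closed. Since $E_0E$ maps onto the continuous $k$-valued functions on $\GG$, there is a $b$ such that $\rho(b)$ is congruent to the characteristic function $1_U$ modulo the maximal ideal. The function $\rho(b)$ factors through a finite quotient of $Z$, so the $R$-algebra it generates is finite over $R$ and hence complete. This algebra therefore contains $\lim_r\rho(b)^{2^r}=1_U$.

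We conclude that $\bar\ell$ is integration against an $R$-valued measure on $Z$. Lift this measure to $\mu\in E_0[[Z]]$. The functional of $q-\mu$ has values in $2E_*$, so $q-\mu\in 2\Lambda$ by \eqref{Lambda}.
\end{proof}

\begin{prop}\label{iterates}
Let $w\in\Lambda_2$ be central modulo $2$, and suppose $w(1)\equiv\sv_1$ modulo $2$. Then there is a $b\in\Lambda_2$ such that the derivation $D=D_{w-2b}$ satisfies
$$
(D^mg)(1)\equiv t_1(g)^m\pmod{\mm}
$$
for all $g\in\GG$ and $m\geq1$.
\end{prop}

\begin{proof}
By Proposition \ref{centralizer} we can write $w=\sv_1+\mu+2b$ with $\mu\in E_2[[Z]]$. The total mass of $\mu$ is divisible by $2$. Moving it into $2b$, we may assume that it is zero.

For $g\in\GG$, the measure ${}^g\mu=g\mu g^{-1}$ is obtained by applying $g$ to the values of $\mu$. Since $\mu$ is central modulo $2$, these values are $\GG$-invariant modulo $2$. The group $k^\times$ has no nonzero invariants in $K_2$, because $n\geq2$. Hence the values of $\mu$ lie in $\mm$.

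The subgroup $Z$ acts trivially on $K_*$, so there is a ring homomorphism $\Lambda\to K_*[[\GG/Z]]$. Let $\fa$ be its kernel, a closed ideal. We claim that $D_\mu(\Lambda)\subseteq\fa$. By continuity it is enough to check this on $\GG$ and on $E_*$.
\begin{itemize}
\item For $g\in\GG$ we have $D_\mu(g)=\frac12({}^g\mu-\mu)g$. The first factor is a measure on $Z$ of total mass zero, so it lies in $\fa$.
\item For $e\in E_{2m}$, the element $D_\mu(e)$ is $\mu$ multiplied by the function $z\mapsto\frac12(1-z^{-m})e$. Its values lie in $\mm$, so it lies in $\fa$.
\end{itemize}

For $z\in Z$ we have $t_1(zg)-t_1(g)=\frac12(z^{-1}-1)g(\sv_1)\in\mm$. Thus $t_1$ is a function on $\GG/Z$ modulo $\mm$, and $D_{\sv_1}$ preserves $\fa$. It follows that $D=D_{\sv_1}+D_\mu$ preserves $\fa$ and agrees with $D_{\sv_1}$ on $\Lambda/\fa$. Therefore $D^mg\equiv t_1(g)^mg$ modulo $\fa$. The elements of $\fa$ have total mass in $\mm$, and the result follows.
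\end{proof}

We will also need a small vanishing result.

\begin{lem}\label{noinvariants}
Let $1\leq j<n$. Then $E_*/(I_jE_*+\mm^2)$ has no nonzero $\GG$-invariants in the degree of $v_{j+1}$.
\end{lem}

\begin{proof}
In this degree the quotient has a $k$-basis consisting of the elements $\sv_iu^{2^i-2^{j+1}}$ with $j\leq i\leq n$. They are eigenvectors for $k^\times$. Since $2$ has order $n$ modulo $2^n-1$, only the one with $i=j+1$ is fixed. An invariant therefore has the form $\lambda\sv_{j+1}$ with $\lambda\in k$. By \eqref{action}, an element $g\in\SS$ changes it by $\lambda\sv_jt_1(g)^{2^j}$. Choosing $g$ with $t_1(g)\notin\mm$ gives $\lambda=0$.
\end{proof}

\section{Comparing the two models}\label{sec:compare}

From here through Theorem \ref{Knrigid}, $\one=L_{K(n)}S^0$ and $\Phi:h\Sp_{K(n)}\to h\cC$ is an exact equivalence, with $n\geq 1$.

\subsection{The comparison functor}
Since $h\cC$ has coproducts, $\cC$ has all small colimits \cite[\S1.4.4]{HA}, and so it is tensored over spectra. We obtain adjoint functors
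$$
F=(-)\otimes\Phi\one:\Sp\rightleftarrows\cC:G=\map(\Phi\one,-).
$$
Define
$$
A=\map(\Phi E,\Phi E),\qquad Y=G(\Phi E).
$$
Then $A$ is a ring spectrum and $Y$ is an $A$-module. The equivalence $\Phi$ identifies $\pi_*A$ with the ring $\Lambda$ and $\pi_*Y$ with the $\Lambda$-module $E_*$. We write $1\in\pi_0Y$ for the class of the unit $\iota:\one\to E$.

Put $P=BP_*A$ and $N=BP_*Y$. Then $P$ is a comodule algebra in which the image of $BP_*$ is central, and $N$ is a $P$-module with a compatible coaction. By Lemma \ref{acyclic} both are acyclic, and
$$
\Prim\,P=\Lambda,\qquad \Prim\,N=E_*.
$$
By \eqref{socle}, $N$ is torsion-free. So $N/2$ is acyclic with primitives $E_*/2$. The element $v_1\cdot 1$ is primitive in $N/2$, and we call it $c_1\in E_2/2$.

\subsection{The class $\eta$}
There are two candidates for $\eta$ in $\pi_1\one$: the usual one, and the class $\eta'$ with $\Phi(\eta')=F(\eta)$. Both are killed by $2$. Fix a triangle
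$$
\one\xrightarrow{2}\one\xrightarrow{i}\one/2\xrightarrow{\delta}\Sigma\one.
$$

\begin{lem}\label{twoetas}
We have $\eta'=\eta+\eta\alpha+2x$ for some $\alpha\in\pi_0\one$ and $x\in\pi_1\one$ with $2\alpha=0$ and $4x=0$.
\end{lem}

\begin{proof}
Twice the identity of the Moore spectrum $S/2$ is the composite of the pinch map, $\eta$, and the inclusion of the bottom cell. Apply the two exact functors $L_{K(n)}$ and $\Phi^{-1}F$ to this relation. Each carries the defining triangle of $S/2$ to one isomorphic to the triangle above. Hence
$$
i\eta\delta=2\cdot\mathrm{id}_{\one/2}=i\eta'\delta.
$$
So $i(\eta'-\eta)=2\beta$ for some $\beta\in\pi_1(\one/2)$. Let $\alpha=\delta\beta$. Then $2\alpha=0$ and $2\beta=i\eta\alpha$. Thus $i$ kills $\eta'-\eta-\eta\alpha$, and this class has the form $2x$. It is killed by $2$, so $4x=0$.
\end{proof}

\begin{prop}\label{cone}
We have $c_1=\sv_1$ in $E_2/2$.
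\end{prop}

\begin{proof}
Let $E/2$ be a cone of $2:E\to E$. Since $\pi_1(E/2)=0$, the unit extends uniquely to a map $\bar\iota:\one/2\to E/2$. For $\xi\in\pi_1\one$ with $2\xi=0$, choose $\tilde\xi\in\pi_2(\one/2)$ with $\delta\tilde\xi=\xi$, and set
$$
h(\xi)=\bar\iota\,\tilde\xi\in\pi_2(E/2)=E_2/2.
$$
The element $-1\in Z$ acts on $E_2$ by $-1$, so $\iota$ is zero on $\pi_2$. Thus $h$ is a well-defined homomorphism. Its definition uses only the triangulated structure.

Let $\tilde\eta\in\pi_2(S/2)$ be a lift of $\eta$. Its Hurewicz image is $v_1\in BP_2/2$, so $h(\eta)=\sv_1$. For the same reason $c_1$ is the class
$$
1\wedge\tilde\eta\in\pi_2(Y\wedge S/2)=E_2/2.
$$
Now $Y\wedge S/2\simeq G(S/2\otimes\Phi E)$, and $1\wedge\tilde\eta$ is adjoint to the composite
$$
S^2\otimes\Phi\one\xrightarrow{\ \tilde\eta\otimes 1\ }S/2\otimes\Phi\one\xrightarrow{\ 1\otimes\Phi\iota\ }S/2\otimes\Phi E.
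$$
The first map is a lift of $\Phi(\eta')$ and the second extends $\Phi\iota$. Therefore $c_1=h(\eta')$.

It remains to show that $h$ kills the two error terms of Lemma \ref{twoetas}. First, $h(\eta\alpha)=\sv_1\iota(\alpha)$, which is zero because $E_0$ is torsion-free. Second, $x$ lifts to $\pi_2(\one\wedge S/4)$, and reduction from $S/4$ to $S/2$ carries this lift to a lift of $2x$. So $h(2x)$ is the reduction of an element of $E_2/4$ fixed by $-1\in Z$. Such an element is killed by $2$, and hence reduces to zero.
\end{proof}

\section{Constructing the classes $c_j$ in $\pi_*Y$}\label{sec:classes}

We now show that Proposition \ref{cone} determines the action of $v_2,\dots,v_n$ to first order.

\begin{thm}\label{classes}
There are elements $c_0=2,c_1,\dots,c_n$ of $E_*$, with $|c_j|=|v_j|$, such that the following hold for $0\leq j\leq n$. Write $J_j=(c_0,\dots,c_{j-1})$.
\begin{enumerate}
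\item The comodule $N/I_jN$ is acyclic, and the Hurewicz map identifies its primitives with $E_*/J_j$.
\item On these primitives $v_j$ acts as multiplication by $c_j$. It acts injectively on $N/I_jN$.
\item We have $c_j\equiv\sv_j$ modulo $J_j+\mm^2$.
\end{enumerate}
In particular $J_n=\mm$, and $v_n$ acts on $\Prim(N/I_nN)=K_*$ as multiplication by $\sv_n$.
\end{thm}

The tool is an element of $P$ which plays the part of $t_1$.

\begin{lem}\label{tau}
Suppose $n\geq2$. There is an element $\tau\in P_2$ with the following properties.
\begin{enumerate}
\item For $a\in\Lambda$, the commutator $D(a)=\tau a-a\tau$ lies in $\Lambda$.
\item For $g\in\GG$ and $m\geq 1$ we have $(D^mg)(1)\equiv t_1(g)^m$ modulo $\mm$.
\item For $j\geq1$ the element
$$
w_{j+1}=v_{j+1}+v_j\tau^{2^j}+v_j^2\tau
$$
is primitive in $P/I_jP$, and for $a\in\Lambda$ we have
\begin{equation}\label{commutator}
w_{j+1}a-aw_{j+1}\equiv v_jD^{2^j}(a)+v_j^2D(a)\pmod{2P}.
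\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The element $t_1\otimes1$ is a $1$-cocycle in the cobar complex of $P$. Since $P$ is acyclic, there is a $\tau$ with $d(\tau)=t_1\otimes1$; that is,
$$
\psi(\tau)=1\otimes\tau-t_1\otimes1.
$$
The element $t_1\otimes 1$ is central in $BP_*BP\otimes_{BP_*}P$. So the commutator of $\tau$ with a primitive is primitive, which proves (1).

Since $d(v_1)=2t_1\otimes1$, the element $w=v_1-2\tau$ is primitive and so lies in $\Lambda_2$. As $v_1$ is central in $P$, we have $aw-wa=2D(a)$. Thus $w$ is central modulo $2$ and $D=D_w$. Moreover $w(1)\equiv c_1=\sv_1$ modulo $2$, by Proposition \ref{cone}. Let $b$ be as in Proposition \ref{iterates}, and replace $\tau$ by $\tau+b$. This does not change $d(\tau)$, and it replaces $w$ by $w-2b$. Now (2) holds.

The two terms of $\psi(\tau)$ commute, so $d(\tau^{2^j})\equiv t_1^{2^j}\otimes1$ modulo $2$. Since $v_j$ is invariant modulo $I_j$, formula \eqref{etaR} gives $d(w_{j+1})\equiv0$ modulo $I_j$.

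Finally, in a ring of characteristic $2$, taking the commutator with an element twice is the same as taking the commutator with its square. Hence $\tau^{2^j}a-a\tau^{2^j}\equiv D^{2^j}(a)$ modulo $2$. As $v_j$ and $v_{j+1}$ are central, \eqref{commutator} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes}]
We use induction on $j$. The case $j=0$ is in Section \ref{sec:compare}, so suppose $j<n$ and the result holds through $j$.

By (2) there is a short exact sequence of comodules
$$
0\to N/I_jN\xrightarrow{\ v_j\ }N/I_jN\to N/I_{j+1}N\to0,
$$
up to a shift of degree. Its long exact sequence proves (1) for $j+1$.

Multiplication by $v_{j+1}$ preserves the primitives $E_*/J_{j+1}$ and commutes with $\Lambda$, which contains $E_*$. So it is multiplication by the element $v_{j+1}\cdot1$. Let $c_{j+1}\in E_*$ be a representative of this element.

We next prove (3). If $j=0$ it is Proposition \ref{cone}. So suppose $j\geq1$, and therefore $n\geq 2$. By Lemma \ref{tau}, the element
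$$
y=w_{j+1}\cdot1\in N/I_jN
$$
is primitive. It thus lies in $E_*/J_j$, and it reduces to $c_{j+1}$ modulo $c_j$. Let $g\in\GG$. Since $g(1)=1$, applying \eqref{commutator} with $a=g$ to the element $1$ gives
$$
y-g(y)=c_j\,(D^{2^j}g)(1)+c_j^2\,(Dg)(1)\qquad\text{in }E_*/J_j.
$$
By the inductive hypothesis, $J_j+\mm^2=I_jE_*+\mm^2$, and modulo this ideal $c_j\equiv\sv_j\in\mm$. So Lemma \ref{tau}(2) and \eqref{action} give
$$
g(y)-y\equiv\sv_jt_1(g)^{2^j}\equiv g(\sv_{j+1})-\sv_{j+1}\pmod{I_jE_*+\mm^2}.
$$
Thus $y-\sv_{j+1}$ is invariant modulo this ideal. By Lemma \ref{noinvariants} it lies in the ideal, which proves (3).

It follows from (3) that, after scaling by powers of $u$, the elements $c_0,\dots,c_j$ are part of a regular system of parameters of $E_0$. Hence $E_*/J_{j+1}$ is a graded domain, and by (3) the class of $c_{j+1}$ in it is not zero. So $v_{j+1}$ is injective on the primitives of $N/I_{j+1}N$. By \eqref{socle} it is injective on the whole comodule. This completes (2).
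\end{proof}

\section{The mapping spectrum argument}\label{sec:mapping}

We can now identify the mapping spectrum $Y$.

\begin{prop}\label{YisE}
There is an equivalence of spectra $f:Y\to E$.
\end{prop}

\begin{proof}
Let $Q=\Prim(N/I_nN)$. By Theorem \ref{classes} it is isomorphic to $K_*$ as a module over $\FF_2[v_n^{\pm1}]$. Consider the map of comodules
$$
BP_*/I_n\otimes_{\FF_2[v_n]}Q\longrightarrow N/I_nN.
$$
Its source is a sum of shifts of $v_n^{-1}BP_*/I_n$ and has primitives $Q$. So the map is injective, by \eqref{socle}. Applying the exact functor $E_*\otimes_{BP_*}(-)$, we obtain an injection of $K_*$-modules
$$
K_*\otimes_{\FF_2[v_n^{\pm1}]}Q\longrightarrow\pi_*(E\wedge Y)/\mm.
$$
The isomorphism $Q\cong K_*$ therefore extends to a $K_*$-linear functional on the target.

By Theorem \ref{classes}(2) and the same exactness, $\sv_0,\dots,\sv_{n-1}$ is a regular sequence on $\pi_*(E\wedge Y)$. By Remark \ref{lift}, our functional is induced by a map $f:Y\to E$.

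The comodule $BP_*E$ is extended from $E_*$. So for $0\leq j\leq n$ the map $f$ induces an additive map
$$
f_j:E_*/J_j=\Prim(N/I_jN)\longrightarrow\Prim(BP_*E/I_j)=E_*/I_jE_*.
$$
Here $f_0=\pi_*f$, and $f_n$ is bijective by construction.

Let $j<n$. Since $BP_*f$ commutes with $v_j$, we have $f_j(c_jx)=\sv_jf_j(x)$. The map induced by $f_j$ on the cokernels of $c_j$ and $\sv_j$ is $f_{j+1}$. Both elements are non-zero-divisors lying in $\mm$, so in each degree the source and target are complete and separated for the filtrations by their powers. If $f_{j+1}$ is bijective, then $f_j$ is bijective on associated graded groups, and hence bijective. By descending induction, $\pi_*f$ is an isomorphism.
\end{proof}

The equivalence $f$ need not commute with the operations. It defines a homomorphism of graded rings
$$
\varphi:\Lambda\to\Lambda,\qquad\varphi(a)=f\circ G\Phi(a)\circ f^{-1}.
$$

\begin{prop}\label{phi}
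The map $\varphi$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\theta=\pi_*f$. This is an additive automorphism of $E_*$, and $\varphi(a)$ acts on $E_*$ as $\theta a\theta^{-1}$. So $\varphi$ is injective by Lemma \ref{faithful}. Since $\varphi(u)$ is a unit, it is enough to prove surjectivity in degree zero.

Let $\mathcal{S}_r$ be the set of graded $\Lambda$-submodules of $E_*$ whose degree zero part has index at most $r$ in $E_0$. Each is an ideal containing $\mm^r$, so $\mathcal{S}_r$ is finite. If $M\in\mathcal{S}_r$, then $M$ is stable under $\varphi(\Lambda)$, and so $\theta^{-1}M\in\mathcal{S}_r$. Thus $\theta^{-1}$ permutes $\mathcal{S}_r$ and preserves the intersection $M_r$ of its members. The $M_r$ form a descending chain. Their intersection is zero, because every power of $\mm$ belongs to some $\mathcal{S}_r$.

Let $\Lambda(r)$ be the image of $\Lambda_0$ in the ring of degree zero additive endomorphisms of the finite graded group
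$$
\bigoplus_{|t|\leq r}(E_*/M_r)_t.
$$
Conjugation by $\theta$ maps the finite set $\Lambda(r)$ injectively to itself, and hence onto itself.

Fix $b\in\Lambda_0$. For each $r$, the elements $a\in\Lambda_0$ such that $\theta a\theta^{-1}$ agrees with $b$ on this finite group form a nonempty closed set. These sets decrease with $r$. By compactness there is an $a$ in all of them. Then $\varphi(a)$ and $b$ act in the same way on $E_*$, so $\varphi(a)=b$ by Lemma \ref{faithful}.
\end{proof}

The next result is the $K(n)$-local half of Theorem \ref{main}.

\begin{thm}\label{Knrigid}
The functor $G$ takes values in $\Sp_{K(n)}$, and $F$ and $G$ are inverse equivalences between $\Sp_{K(n)}$ and $\cC$. The unit map $S^0\to\map(\Phi\one,\Phi\one)$ is a $K(n)$-localization.
\end{thm}

\begin{proof}
For every spectrum $X$, adjunction and $f$ give an isomorphism
\begin{equation}\label{cohomology}
[FX,\Phi E]_*\cong[X,Y]_*\cong[X,E]_*.
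\end{equation}
If $X$ is $K(n)$-acyclic, these groups vanish, and $FX=0$ by Proposition \ref{HSfacts}(1). Hence $G$ takes $K(n)$-local values, and the adjunction restricts to one between $\Sp_{K(n)}$ and $\cC$.

Let $e:FE\to\Phi E$ be adjoint to $f^{-1}$. Under \eqref{cohomology}, the map
$$
e^*:[\Phi E,\Phi E]_*\longrightarrow[FE,\Phi E]_*
$$
is $\varphi$. By Propositions \ref{phi} and \ref{HSfacts}(1), $e$ is an equivalence. The composite of the unit $E\to GFE$ with $G(e)$ is $f^{-1}$. So the unit of the adjunction is an equivalence at $E$.

Let $V$ be a finite complex of type $n$. By \eqref{cohomology} and Proposition \ref{HSfacts}(3), $FV$ is compact in $\cC$. Since $L_{K(n)}V$ is a compact generator and $[V,G(-)]_*=[FV,-]_*$, the functor $G:\cC\to\Sp_{K(n)}$ preserves coproducts.

The objects at which the unit is an equivalence therefore form a localizing subcategory of $\Sp_{K(n)}$. It contains $E$, so it is everything, by Proposition \ref{HSfacts}(2). Thus $F$ is fully faithful. Its right adjoint detects equivalences, since $\pi_*G\Phi X\cong\pi_*X$. So the two functors are inverse equivalences. The last statement is the case of the unit at $\one$.
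\end{proof}

We now assemble the layers.

\begin{thm}\label{Enrigid}
Theorem \ref{main} holds for $\cL=\Sp_n$.
\end{thm}

\begin{proof}
Let $\Phi:h\Sp_n\to h\cC$ be an exact equivalence, and put
$$
T(X)=\map(\Phi L_nS^0,\Phi X).
$$
Then $T$ is exact and $\pi_*TX\cong\pi_*X$. Since $L_n$ is smashing \cite[Theorem 7.5.6]{Rav92}, it follows that $T$ preserves wedges.

For $1\leq m\leq n$, the images under $\Phi$ of the $K(m)$-local spectra span a stable subcategory of $\cC$, to which Theorem \ref{Knrigid} applies. If $X$ is $K(m)$-local, then $\map(\Phi L_{K(m)}S^0,\Phi X)\to TX$ is an isomorphism on homotopy groups. We draw two conclusions.
\begin{enumerate}
\item[(a)] The composite $S^0\to T(L_nS^0)\to T(L_{K(m)}S^0)$ is a $K(m)$-equivalence.
\item[(b)] If $V_m$ is a finite complex of type $m$, then $T(L_mV_m)$ is a compact object of $\Sp_{K(m)}$, because $L_mV_m=L_{K(m)}V_m$ is one. In particular it is $E(n)$-local, and it is $K(j)$-acyclic for $j\neq m$.
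\end{enumerate}
The last sentence of (b) also holds for $m=0$ and $V_0=S^0$, since $T(L_0S^0)$ has rational homotopy groups.

An $E(n)$-local spectrum $X$ is a finite extension of its monochromatic layers $M_mX$, for $0\leq m\leq n$. The layer $M_mX$ lies in the localizing subcategory generated by $L_mV_m$, and it is zero if $X$ is $K(m)$-acyclic \cite[Theorem 6.19 and Proposition 7.10]{HS}. So (b) implies that $TX$ is always $E(n)$-local, and that $TX$ is $K(m)$-acyclic whenever $X$ is.

Apply this to the fiber of $L_nS^0\to L_{K(m)}S^0$. Together with (a), it shows that the unit $S^0\to T(L_nS^0)$ is a $K(m)$-equivalence for $1\leq m\leq n$. It is also a rational equivalence, because the rational homotopy ring of the target is that of $L_nS^0$, namely $\mathbb{Q}$. Hence it is an $E(n)$-localization.

We have shown that $\map(\Phi L_nS^0,-)$ is a functor $\cC\to\Sp_n$ which preserves coproducts, and that the unit of its adjunction with $(-)\otimes\Phi L_nS^0$ is an equivalence at the generator $L_nS^0$. So the left adjoint is fully faithful. The right adjoint detects equivalences, and the result follows.
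\end{proof}

This completes the proof of Theorem \ref{main}. One consequence is that invertibility can be recognized from the triangulated structure and the sphere, without the smash product.

\begin{cor}
Let $p=2$ and let $\cL$ be $\Sp_{K(n)}$ or $\Sp_n$. An object of $\cL$ is invertible if and only if it is the image of $\one$ under an exact self-equivalence of $h\cL$.
\end{cor}

\begin{proof}
Smashing with an invertible object is such a self-equivalence. Conversely, Theorem \ref{main} with $\cC=\cL$ shows that the local smash product with $\Phi\one$ is an equivalence, so $\Phi\one$ is invertible.
\end{proof}

\begin{rem}
If $\cC$ underlies a stable model category, then $F$ is modeled by a left Quillen functor out of spectra \cite[Theorem 5.1]{SS}. By Theorem \ref{main} it is a Quillen equivalence out of the localized model category. This is the form in which \cite{Ro} and \cite{Is} state the case $n=1$.
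\end{rem}

\begin{rem}
We do not settle the case of odd primes which are small compared with $n$, such as $n=2$ and $p=3$. There twice the identity of $S/2$ has no direct analogue, since $S/p$ is killed by $p$, and a replacement for Lemma \ref{twoetas} would have to fail at large primes. Nor do we claim that $\Phi$ itself lifts to an equivalence of $\infty$-categories: we show only that some equivalence agrees with it on the sphere.
\end{rem}

\end{document}
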